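\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\mathrm e}
\newcommand{\imag}{\mathrm i}
\newcommand{\diff}{\mathrm d}
\newcommand{\dA}{\,\diff A}
\renewcommand{\d}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Qh}{\widehat Q}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\berez}{\mathfrak B}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

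\begin{document}

\title[Berezin transform for general droplets]
{Berezin transform and Szeg\H{o}--Widom asymptotics for general droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_{m,n}$ be the reproducing kernel of the polynomials of degree
less than $n$ in $L^2(\e^{-mQ}\diff A)$, and let
$B^{\langle z_0\rangle}_{m,n}$ be the probability measure with density
$|K_{m,n}(\cdot,z_0)|^2\e^{-mQ}/K_{m,n}(z_0,z_0)$. Ameur, Hedenmalm and
Makarov showed that, as $m\to\infty$ and $n-m\tau\to0$, it tends to
$\delta_{z_0}$ at non-degenerate interior points of the droplet, and to
harmonic measure at exterior points when $Q=|z|^2$.

For weights of class $\calC^{1,1}$, and with no regularity assumption on
the free boundary, we prove convergence to $\delta_{z_0}$ on the closure
of each component of the bulk, and convergence to harmonic measure when
the coincidence set is a connected finite union of such closures.

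When $Q$ is real-analytic and strictly subharmonic near the boundary of
the coincidence set, we find the leading asymptotics of $K_{m,n}$, of the
orthonormal polynomials and of $B^{\langle z_0\rangle}_{m,n}$ everywhere
off the droplet, under no geometric hypothesis: several components,
cusps, double points and outposts are all allowed. The answer is a
weighted Szeg\H{o} kernel which depends on the masses of the components
modulo $1/m$. It follows that harmonic measure is the limit throughout a
complementary component if and only if that component is simply connected
and has no outposts. If it has no outposts and the masses are rationally
independent, every representing measure for $z_0$ is a subsequential
limit.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Berezin measures.}
Let $Q:\C\to\R$ be a weight, $m$ a large positive number and $n$ a
positive integer. The analytic polynomials $p$ of degree at most $n-1$
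with
\[
\|p\|_{mQ}^2=\int_\C|p|^2\e^{-mQ}\dA<\infty,\qquad
\diff A=\diff x\,\diff y/\pi,
\]
form a Hilbert space $H_{m,n}$, whose reproducing kernel we call
$K_{m,n}$. The \emph{Berezin measure} rooted at $z_0\in\C$ and the
\emph{Berezin transform} are
\[
\diff B^{\langle z_0\rangle}_{m,n}(z)=
\frac{|K_{m,n}(z,z_0)|^2}{K_{m,n}(z_0,z_0)}\e^{-mQ(z)}\dA(z),\qquad
\berez_{m,n}f(z_0)=\int_\C f\,\diff B^{\langle z_0\rangle}_{m,n}.
\]
In the random normal matrix model, the probability measure
$B^{\langle z_0\rangle}_{m,n}$ describes the charge displaced by an
eigenvalue at $z_0$. We ask where it goes when $m\to\infty$ and $n/m$
approaches a number $\tau$.

\subsection{The weights and their coincidence sets.}\label{weights}
Throughout, $Q$ is of class $\calC^{1,1}$ (its gradient is locally
Lipschitz), $Q(z)\ge\rho\log|z|^2$ for large $|z|$, and $0<\tau<\rho$.
Let $\Qh_\tau$ be the largest subharmonic minorant of $Q$ which is at
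most $\tau\log|z|^2+\calO(1)$ at infinity, and put
$S_\tau=\{Q=\Qh_\tau\}$. Then $S_\tau$ is compact and increases with
$\tau$, while $\Qh_\tau$ is of class $\calC^{1,1}$, is harmonic off
$S_\tau$, and equals $\tau\log|z|^2+\calO(1)$ at infinity
\cite[Subsect.~2.1]{AHM}. Consequently
\[
\diff\sigma_\tau=\Delta\Qh_\tau\dA=\mathbf 1_{S_\tau}\Delta Q\dA
\]
is a positive measure of mass $\tau$. We omit the index $\tau$ when it is
not being varied.

\subsection{Notation.}
We write $\Delta=\d\dbar$, $\diff s$ for arclength, $\C^*$ for the
Riemann sphere, $\D(a;r)$ for an open disk and $S^\circ$ for the interior
of $S$. Measures converge in the sense of testing against bounded
continuous functions, the class of which is $\calC_b(\C)$. Positive
constants $c,C$ are independent of $m$ and $n$.

\subsection{Earlier work.}
Ameur, Hedenmalm and Makarov proved that
$B^{\langle z_0\rangle}_{m,n}\to\delta_{z_0}$ if $Q\in\calC^2$,
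$z_0\in S^\circ$ and $\Delta Q(z_0)>0$, and that the limit is harmonic
measure if $Q=|z|^2$ and $z_0\notin S$
\cite[Th.~2.3 and Th.~2.11]{AHM}. They took up the exterior problem for
real-analytic weights in \cite[Sect.~7]{AHM2}. For a complementary
component bounded by one non-singular analytic Jordan curve, near which
$Q$ is real-analytic, much more is now known: Hedenmalm and Wennman gave
full expansions of the orthogonal polynomials \cite{HW} and of normalized
kernels \cite{HW2}, and Ameur and Cronvall obtained Szeg\H{o} type
asymptotics for $K_{m,n}$ \cite{AC}.

Beyond that case, the exterior results known to us require special
structure. They concern radial weights with a spectral gap \cite{ACC},
explicit models such as that of \cite{BY}, or a ring-shaped gap or a
curve of $S$ outside the droplet (an \emph{outpost}) subject to
compatibility conditions \cite{AC2}, \cite{AJ}. The closest is the paper
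of Ameur and Jahic \cite{AJ}. It treats one outpost, which must be a
level curve of the exterior conformal map, under a further condition on
$\Delta Q$. For general droplets with several non-singular components,
Cronvall and Wennman \cite{CW} have proved universality at the edge,
which is a statement about the microscopic scale.

\section{Main results}

\subsection{Point masses and harmonic measure.}
By the \emph{bulk} we mean the largest open subset of $S$ on which
$\Delta Q>0$ almost everywhere. For $Q\in\calC^2$ it contains
$S^\circ\cap\{\Delta Q>0\}$.

\begin{thm}\label{thA}
Let $Q\in\calC^{1,1}$, let $m\to\infty$, and let $z_m\to z_0\in\C$.
\begin{enumerate}
\item[(i)] If $\liminf n/m\ge\tau$ and $z_0$ lies in the closure of a
component of the bulk, then
$B^{\langle z_m\rangle}_{m,n}\to\delta_{z_0}$.
\item[(ii)] Suppose that $S$ is connected and is the union of the
closures of finitely many components of the bulk. If $n/m\to\tau$ and
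$z_0\notin S$, then $B^{\langle z_m\rangle}_{m,n}$ converges to harmonic
measure at $z_0$ for the component of $\C^*\setminus S$ containing $z_0$.
\end{enumerate}
\end{thm}

\begin{proof} See Sect.~\ref{secA}. \end{proof}

This contains both of the theorems of \cite{AHM} quoted above. Part (i)
covers boundary points, however irregular, as well as points where
$\Delta Q$ vanishes. Since the root may move, it gives
$\berez_{m,n}f\to f$ uniformly on the closure of each component of the
bulk. Part (ii) applies, for instance, whenever $S$ is the closure of a
domain on which $\Delta Q>0$ a.e. We shall see that connectedness cannot
be dropped.

\subsection{Real-analytic weights.}\label{setup}
For the remaining results we assume:
\begin{equation}\tag{A}\label{A}
\text{$Q$ is real-analytic and $\Delta Q>0$ in a neighbourhood of $\d S$.}
\end{equation}
We call $D=\overline{S^\circ}$ the \emph{droplet} and put
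$W=\C^*\setminus D$. The following lemma is a known consequence of
Sakai's regularity theorem.

\begin{lem}\label{shape}
Under \eqref{A}, the sets $S^\circ$, $D$ and $W$ have finitely many
components, and $\d D$ consists of analytic arcs with finitely many cusps
and double points. The set $S\setminus D$ is the union of a finite set
and a set $\Gamma_0$ made up of finitely many disjoint analytic Jordan
curves, the \emph{outposts}.
\end{lem}

\begin{proof} See Subsect.~\ref{sakai}. \end{proof}

Let $D_1,\dots,D_N$ be the components of $D$, put $\tau_j=\sigma(D_j)$,
and fix $a_j\in D_j^\circ$. Up to a constant,
$\Qh(z)=\int\log|z-\zeta|^2\diff\sigma(\zeta)$. The function
$\int_{D_j}\log|z-\zeta|\,\diff\sigma(\zeta)-\tau_j\log|z-a_j|$ is
harmonic in $\C^*\setminus D_j$, all of whose components are simply
connected. Hence there is a holomorphic function $h$ on $W$, real at
$\infty$, with
\begin{equation}\label{hdef}
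\Qh(z)=2\re h(z)+\sum_j\tau_j\log|z-a_j|^2,\qquad z\in W\cap\C.
\end{equation}
Let $n-m\tau$ stay bounded. Choose integers $n_j$ with $\sum n_j=n-1$ so
that the vector $t=t(m,n)$ with entries $t_j=m\tau_j-n_j$ stays bounded,
and put
\[
\Phi_{m,n}(z)=m^{1/4}\e^{mh(z)}\prod_j(z-a_j)^{n_j}.
\]
For $p\in H_{m,n}$ the quotient $p/\Phi_{m,n}$ is holomorphic on all of
$W$, including $\infty$.

\begin{defn}
For $t\in\R^N$, define a measure on $\Gamma=\d D\cup\Gamma_0$ by
\[
\diff\mu_t=\frac{w_t\,\diff s}{\sqrt{2\pi\Delta Q}},\qquad
w_t(z)=\prod_j|z-a_j|^{-2t_j}.
\]
Let $\calE$ be the Smirnov space $E^2$ of $W$, described concretely in
Subsect.~\ref{smirnov}. We give it the norm
$\|F\|_t^2=\int_\Gamma|F|^2\diff\mu_t$ and denote the reproducing kernel
by $R_t(z,w)$. For $z_0\in W$ we define a probability measure on $\Gamma$
by
\[
\diff\beta_t^{\langle z_0\rangle}(z)=
\frac{|R_t(z,z_0)|^2}{R_t(z_0,z_0)}\,\diff\mu_t(z).
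\]
\end{defn}

\subsection{The asymptotic formula.}
Our principal result is the following.

\begin{thm}\label{thB}
Assume \eqref{A}. Let $m\to\infty$ with $n-m\tau$ bounded, and put
$t=t(m,n)$. Then
\begin{equation}\label{kernel}
K_{m,n}(z,w)=\Phi_{m,n}(z)\overline{\Phi_{m,n}(w)}\,
\big(R_t(z,w)+o(1)\big),
\end{equation}
and, for each $f\in\calC_b(\C)$,
\begin{equation}\label{berlim}
\berez_{m,n}f(w)=\int_\Gamma f\,\diff\beta_t^{\langle w\rangle}+o(1).
\end{equation}
Both errors are uniform for $z,w\in\C$ at distance at least $\eps$ from
$D$, for any fixed $\eps>0$.
\end{thm}

\begin{cor}\label{onp}
In the same situation, and with the same uniformity, the orthonormal
polynomial of degree $n-1$ with positive leading coefficient equals
\[
\Phi_{m,n}(z)\bigg(\frac{R_t(z,\infty)}{\sqrt{R_t(\infty,\infty)}}
+o(1)\bigg).
\]
\end{cor}

\begin{proof} See Sect.~\ref{secB} for both statements. \end{proof}

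\begin{rem}
Suppose that \eqref{A} holds and $\Delta Q>0$ a.e.\ on $S$. This is so
whenever $Q$ is real-analytic near $S$ and $\Delta Q>0$ on $\d S$. The
bulk is then $S^\circ$, so Th.~\ref{thA}(i) gives $\berez_{m,n}f\to f$
uniformly on $D$. Together with \eqref{berlim}, this determines the
asymptotics of the Berezin transform at \emph{every} point of the plane.
\end{rem}

\subsection{Which limits occur.}
Let $\Omega$ be a component of $W$ and $\omega_z$ its harmonic measure at
$z$. A \emph{representing measure} for $z_0\in\Omega$ is a probability
measure $\nu\ll\diff s$ on $\d\Omega$ such that
$\int b\,\diff\nu=b(z_0)$ for all bounded holomorphic $b$ on $\Omega$.

\begin{thm}\label{thC}
Assume \eqref{A}, and let $m\to\infty$ with $n-m\tau$ bounded.
\begin{enumerate}
\item[(i)] If $\Omega$ is simply connected and contains no outpost, then
$B^{\langle z\rangle}_{m,n}\to\omega_z$ for all $z\in\Omega\cap\C$. For
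any other $\Omega$ this statement fails along every subsequence.
\item[(ii)] Suppose that $\Omega$ contains no outpost and that
$\tau_1,\dots,\tau_N$ are linearly independent over $\mathbb Q$. For
$z_0\in\Omega\cap\C$, the limit points of
$B^{\langle z_0\rangle}_{n/\tau,n}$ as $n\to\infty$ are precisely the
representing measures for $z_0$.
\end{enumerate}
\end{thm}

\begin{proof} See Sect.~\ref{secC}, which also contains examples.
\end{proof}

\subsection{Sources of the method, and its limits.}
Formulas like that of Cor.~\ref{onp}, and their proof by comparison of
extremal problems, originate in Widom's work on fixed weights on a system
of curves \cite{W}. Our approximate polynomials and their
$\dbar$-correction are modelled on \cite{HW}, \cite{HW2}. The pairing of
a compactness argument with trial functions is used at the microscopic
scale in \cite{CW}. Fractional point charges like those in $w_t$ describe
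subsequential limits in a related problem on outliers \cite{BGNW}. The
representing property of a limiting Berezin measure was observed, in the
setting of one outpost, in \cite{AJ}. Two devices let us dispense with
assumptions on the boundary. Prop.~\ref{cauchy} identifies the Cauchy
transform of a limit measure without any asymptotics for the kernel, and
Lemma~\ref{trial} needs only trial functions which vanish to high order
at the singular points.

Th.~\ref{thB} gives the leading term only, with no rate and at a positive
distance from $D$. In the special geometries of \cite{HW}, \cite{HW2},
\cite{AC} and \cite{AJ}, those papers give finer information.

\section{Preparatory lemmas}

\subsection{The $\dbar$-equation with a growth constraint.}
Here and in Sect.~\ref{secA} we do not assume \eqref{A}. We use
H\"ormander's estimate in the following form (\cite[Sect.~4.2]{H},
\cite[Subsect.~4.2]{AHM}): if $\psi\in\calC^{1,1}$ and $\Delta\psi>0$
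a.e., then $\dbar v=f$ has a solution with
$\int|v|^2\e^{-\psi}\dA\le\int|f|^2\e^{-\psi}(\Delta\psi)^{-1}\dA$,
provided that the right hand side is finite. The next lemma is a variant
of \cite[Cor.~4.5]{AHM}.

\begin{lem}\label{dbar}
Fix $r,M>0$. For all large $m$ and all bounded measurable $f$ vanishing
off $\D(0;r)$, the equation $\dbar v=f$ has a continuous solution with
$v=\calO(|z|^{m\tau-M})$ at infinity and
\[
\int_\C|v|^2(1+|z|^2)\e^{-m\Qh}\dA\le
C\int_\C\frac{|f|^2\e^{-m\Qh}}{1+m\Delta\Qh}\dA,
\]
where $C$ does not depend on $f$.
\end{lem}

\begin{proof}
Put $M_0=(M+2)/\tau$ and $\psi=(m-M_0)\Qh+\log(1+|z|^2)$, with
$m\ge2M_0$. On $\D(0;r)$ we have $\Delta\psi\ge c(1+m\Delta\Qh)$ and
$|\psi-m\Qh|\le C$, and on $\C$ we have
$\psi+\log(1+|z|^2)\le m\Qh+C$. So H\"ormander's solution $v$ satisfies
the inequality. It is continuous, since it differs from the Cauchy
transform of $f$ by an entire function. Near infinity, $v$ is holomorphic
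and $\e^{-\psi}$ is comparable to $|z|^{-2(m\tau-M-1)}$, so the Laurent
series of $v$ contains only powers $z^k$ with $k<m\tau-M-2$.
\end{proof}

\subsection{Limit measures.}
Let $z_m\to z_0\in\C$. By a \emph{limit measure} we mean a subsequential
weak-star limit of $B^{\langle z_m\rangle}_{m,n}$ on the compact space
$\C^*$.

\begin{prop}\label{cauchy}
If $\liminf n/m\ge\tau$, then every limit measure $\nu$ satisfies
\begin{equation}\label{ct}
\int\frac{\diff\nu(z)}{z-a}=\frac1{z_0-a}\qquad
\text{for $\sigma$-almost every $a$.}
\end{equation}
\end{prop}

\begin{proof}
Fix $0<\tau'<\tau$ and $\eps>0$, and let $f$ be bounded, measurable and
zero outside
\[
X=\{a\in S_{\tau'};\ \Delta\Qh_{\tau'}(a)\ge\eps,\ |a-z_0|\ge\eps\}.
\]
The function $g(z)=\int f(a)(z-a)^{-1}\dA(a)$ is continuous on $\C^*$,
and $\dbar g=f$. Let $k=K_{m,n}(\cdot,z_m)/K_{m,n}(z_m,z_m)^{1/2}$. For
large $m$, solve $\dbar v=kf/(z-z_m)$ by Lemma~\ref{dbar}, with $\tau'$
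in place of $\tau$ and $M=2$. Since $\Qh_{\tau'}\le Q$ with equality on
$X$, and $\|k\|_{mQ}=1$, we obtain $\|(z-z_m)v\|_{mQ}^2\le C/m$.

The function $p=gk-(z-z_m)v$ is entire and has finite norm. It is
$\calO(|z|^{n-1})$ once $n\ge m\tau'$, so $p\in H_{m,n}$. Therefore
$\langle p,k\rangle_{mQ}=p(z_m)/k(z_m)=g(z_m)$, which gives
\[
\bigg|\int g\,\diff B^{\langle z_m\rangle}_{m,n}-g(z_m)\bigg|
=\big|\langle(z-z_m)v,k\rangle_{mQ}\big|\le Cm^{-1/2}.
\]
Thus $\int g\,\diff\nu=g(z_0)$. As $f$ is arbitrary, Fubini's theorem
yields \eqref{ct} a.e.\ on $X$. Letting $\eps\to0$, we get \eqref{ct}
$\sigma_{\tau'}$-a.e. Finally, $\sigma_{\tau'}$ is the restriction of
$\sigma$ to $S_{\tau'}$, and the mass $\tau-\tau'$ which it omits is
arbitrarily small.
\end{proof}

\begin{lem}\label{support}
If $n/m\to\tau$, then every limit measure is supported on $S$.
\end{lem}

\begin{proof}
Let $\tau<\tau'<\rho$. By \cite[Lemma~3.5]{AHM}, we have
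$|p|^2\le Cm\|p\|_{mQ}^2\e^{m\Qh_{\tau'}}$ for $p\in H_{m,n}$ and
$n\le m\tau'+1$. The density of the Berezin measure is therefore at most
$Cm\e^{-m(Q-\Qh_{\tau'})}$, so limit measures are supported on
$S_{\tau'}$. The maximum principle gives
$\Qh_{\tau'}\le\tau'\log_+|z|^2+\max_{|\zeta|\le1}Q(\zeta)$. Hence the
decreasing limit of $\Qh_{\tau'}$ as $\tau'\downarrow\tau$ competes in
the definition of $\Qh_\tau$, and must equal $\Qh_\tau$. It follows that
$\bigcap_{\tau'>\tau}S_{\tau'}=S_\tau$.
\end{proof}

\section{The proof of Theorem \ref{thA}}\label{secA}

\subsection{Preliminaries.}
It is enough to identify an arbitrary limit measure $\nu$. Let $\nu_1$ be
its restriction to a large open disk containing $S$, and put
$U(a)=\int\log|z-a|\,\diff\nu_1(z)$. In this disk
$\int(z-a)^{-1}\diff(\nu-\nu_1)(z)$ is holomorphic in $a$, hence equal to
$2\d H$ for a real harmonic function $H$. Let $V$ be a component of the
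bulk. Then \eqref{ct} holds a.e.\ on $V$ with respect to area, so
$\d(U-\log|\cdot-z_0|-H)=0$ on $V$ in the sense of distributions.
Subharmonic functions which agree a.e.\ agree everywhere, and so
\begin{equation}\label{pot}
U(a)=\log|a-z_0|+H(a)+c_V,\qquad a\in V,
\end{equation}
with a real constant $c_V$.

\subsection{Points in the closure of the bulk.}
The argument below is in the spirit of the peak point criterion of Curtis
\cite{Cu}. Let $z_0\in\overline V$. Being connected, $V$ meets the circle
$|a-z_0|=r$ for every small $r>0$, and \eqref{pot} gives
\[
\int\log\big||z-z_0|-r\big|\,\diff\nu_1(z)\le\log r+C.
\]
We average over $0<r<\eps$. For $x\ge0$ we have
$\eps^{-1}\int_0^\eps\log|x-r|\,\diff r\ge\log\max\{x,\eps\}-3$, as one
sees by treating $x\ge2\eps$ and $x<2\eps$ separately. Thus
\[
\int\log\max\{|z-z_0|,\eps\}\,\diff\nu_1(z)\le\log\eps+C.
\]
Divide by the negative number $\log\eps$ and let $\eps\to0$. Dominated
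convergence gives $\nu(\{z_0\})\ge1$, which proves (i).

\subsection{Exterior points.}
In case (ii), Lemma~\ref{support} shows that $\nu=\nu_1$ is supported on
$S$, and we may take $H=0$. A connected set with more than one point is
non-thin at each point of its closure \cite[Th.~3.8.3]{R}. This means
that $U(\zeta)=\limsup_{V\ni a\to\zeta}U(a)$ for $\zeta\in\overline V$,
so \eqref{pot} persists on $\overline V$. Since $S$ is a connected finite
union of such closures, $U-\log|\cdot-z_0|$ is constant on $S$.

The harmonic measure $\omega$ in question is the balayage of
$\delta_{z_0}$ to the continuum $S$, all of whose boundary points are
regular. Its potential therefore also differs from $\log|\cdot-z_0|$ by a
constant on $S$ \cite[Sect.~II.4]{ST}. Thus $\nu$ and $\omega$ have
finite energy, and $\nu-\omega$ has zero mass and zero energy. Such a
signed measure vanishes \cite[Lemma~I.1.8]{ST}. \hfill$\qed$

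\section{A conformal model for the exterior of the droplet}

\subsection{The proof of Lemma \ref{shape}.}\label{sakai}
From now on \eqref{A} is in force, and we put $u=Q-\Qh$. We recall the
standard reduction to Sakai's theorem (cf.\ \cite{HS}, \cite{AC}). Near
$\zeta\in\d S$ write $Q(z)=\psi(z,\bar z)$ with $\psi$ holomorphic. As
$\d_1\d_2\psi(\zeta,\bar\zeta)\ne0$, the equation
$\d_1\psi(z,w)=\d\Qh(z)$ determines a continuous function $w(z)$ near
$\zeta$. It is holomorphic off $S$ and equals $\bar z$ on $S$, that is,
it is a Schwarz function. By Sakai's regularity theorem \cite{Sa}, either
$\zeta$ is an isolated point of $S$, or one of the following holds near
$\zeta$.
\begin{enumerate}
\item[(a)] \emph{Regular point:} $\d S$ is a non-singular analytic arc,
with $\C\setminus S$ on one side and $S^\circ$ on the other.
\item[(b)] \emph{Double point:} $\C\setminus S$ has two local components,
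bounded by two non-singular analytic arcs which touch only at $\zeta$.
The two regions between the arcs lie in $S^\circ$.
\item[(c)] \emph{Cusp:} $\C\setminus S$ and $\d S$ are the images of an
open half-disk centred at $0$ and of its diameter under a map $T$, which
is holomorphic and injective on the closed half-disk, and $T-\zeta$ has a
double zero at $0$. The other side of the arc lies in $S^\circ$.
\item[(d)] \emph{Degenerate point:} $S$ is a subset of a non-singular
analytic arc, and accumulates at $\zeta$.
\end{enumerate}
In case (d), $S$ has zero area near $\zeta$, so $\Qh$ is harmonic and $u$
is real-analytic there. Hence $u$ vanishes on the whole arc. The
degenerate points thus form a compact analytic one-dimensional manifold
$\Gamma_0$. The points of types (a)--(c) form $\d D$, and near each of
them $S^\circ$ and $W$ have at most two local components. The lemma now
follows from the compactness of $\d S$. \hfill$\qed$

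\subsection{The model.}
Let $\Omega$ be a component of $W$. Each component of
$\C^*\setminus\Omega$ contains some $D_j$. By Koebe's theorem there is
therefore a conformal bijection $\varphi:G\to W$, where $G$ is a finite
union of bounded domains with disjoint closures, each bounded by finitely
many disjoint circles. We take $G$ of diameter less than $1/2$.

In each of the cases (a)--(c), a local component of $W$ is parametrized
by a map $T$ holomorphic on a closed half-disk. By Schwarz reflection,
$\varphi^{-1}\circ T$ extends conformally across the diameter. It follows
that $\varphi$ extends holomorphically across $\d G$, with
$\varphi(\d G)=\d D$. On $\d G$ the map $\varphi$ is injective, except
that a double point has two preimages, and $\varphi'$ vanishes only at
the preimages of cusps, where it has simple zeros. Let $E\subset\d G$ be
a non-empty finite set containing the preimages of all cusps and double
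points, and put $d(\xi)=\dist(\xi,E)$.

For $\eta\in\d G$, let $\xi(\eta,x)$ be the point on the normal through
$\eta$ at signed distance $x$, with $x<0$ in $G$. The \emph{collar} is
the set $\{|x|\le x_0\}$, where $x_0$ is fixed and small. In particular
we require that $\varphi$ maps $\{-x_0\le x<0\}$ into $\C\setminus S$.

By \eqref{hdef},
\[
(h\circ\varphi)'=\Big((\d\Qh)\circ\varphi-
\sum_j\frac{\tau_j}{\varphi-a_j}\Big)\varphi'.
\]
This function is continuous up to $\d G$, and its boundary values are
real-analytic because $\d\Qh=\d Q$ on $S$. So $h\circ\varphi$ extends
holomorphically to the collar. Hence
$\Psi=\Phi_{m,n}\circ\varphi$ has a zero-free holomorphic extension
there, and $u\circ\varphi$ extends from $\{x\le0\}$ to the real-analytic
function
\[
\tilde u=Q\circ\varphi-2\re(h\circ\varphi)
-\sum_j\tau_j\log|\varphi-a_j|^2 .
\]
From the definitions,
\begin{equation}\label{modulus}
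\begin{aligned}
|\Phi_{m,n}|^2\e^{-mQ}&=\sqrt m\,w_t\,\e^{-mu}&&\text{on }W\cap\C,\\
|\Psi|^2\e^{-mQ\circ\varphi}&=\sqrt m\,(w_t\circ\varphi)\,
\e^{-m\tilde u}&&\text{on the collar.}
\end{aligned}
\end{equation}
Both $\tilde u$ and its gradient vanish on $\d G$, and
$\Delta\tilde u=((\Delta Q)\circ\varphi)|\varphi'|^2$. Thus there is a
real-analytic function $A$ on the collar with
\begin{equation}\label{Adef}
\tilde u=x^2A,\qquad
A(\eta)=2\Delta Q(\varphi(\eta))|\varphi'(\eta)|^2
\quad\text{for }\eta\in\d G.
\end{equation}
The measure $\mu_t$ will arise through the resulting identity
\begin{equation}\label{gauss}
\frac{|\varphi'(\eta)|^2}{\pi}\int_\R\e^{-y^2A(\eta)}\diff y=
\frac{|\varphi'(\eta)|}{\sqrt{2\pi\Delta Q(\varphi(\eta))}},\qquad
\eta\in\d G\setminus E.
\end{equation}

\subsection{Estimates near the singular points.}
We use the \L{}ojasiewicz inequality \cite[Th.~6.4]{BM}: if $f_1,f_2$ are
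continuous subanalytic functions on a compact set and every zero of $f_1$
is a zero of $f_2$, then $|f_1|\ge c|f_2|^\kappa$ for some $\kappa>0$.

\begin{lem}\label{loj}
There is an integer $\kappa\ge1$ with the following property. Put
\[
\delta_m=m^{-2/5},\quad r_m=m^{-1/(10\kappa)},\quad
G_m=\{\xi;\ \dist(\xi,G)<\delta_m,\ d(\xi)>r_m\}.
\]
For large $m$, we have $A\ge c\,d^\kappa$ on the part of $G_m$ in the
collar, $\varphi$ is injective on $G_m$, and
$\varphi(G_m\setminus G)\subset D$.
\end{lem}

\begin{proof}
On $\{-x_0\le x\le0\}$, all zeros of $A$ lie in $E$. The divided
difference $\varphi[\xi,\xi']=(\varphi(\xi)-\varphi(\xi'))/(\xi-\xi')$ is
holomorphic for $\xi,\xi'$ near the collar, and on $\d G\times\d G$ it
can vanish only if $\xi\in E$. So for some $\kappa$,
\[
A\ge c\,d^\kappa\quad\text{on }\{-x_0\le x\le0\},\qquad
|\varphi[\eta,\eta']|\ge c\,d(\eta)^\kappa\quad\text{on }\d G\times\d G.
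\]
Let $\xi=\xi(\eta,x)\in G_m\setminus G$, so that $0\le x<\delta_m$ and
$d(\eta)\ge d(\xi)/2\ge r_m/2$. The functions $A$ and
$\varphi[\cdot,\cdot]$ are Lipschitz, and $\delta_m=o(r_m^\kappa)$. Hence
$A(\xi)\ge c\,d(\xi)^\kappa$, and $\varphi[\xi'',\xi']\ne0$ whenever
$\xi''$ is on the segment $[\eta,\xi]$ and $\dist(\xi',\d G)<\delta_m$.
It follows that $\varphi$ is injective on $G_m\setminus G$, and that the
image of $(\eta,\xi]$ avoids $\varphi(\d G)=\d D$. As $\varphi(\eta)$ is
a regular point, this image starts out in $D^\circ$, and so it stays
there. Since $\varphi(G)=W$ is disjoint from $D$, the map $\varphi$ is
injective on all of $G_m$.
\end{proof}

\subsection{The space $\calE$.}\label{smirnov}
Let $H^2(G)$ be the Hardy space of holomorphic functions on $G$ whose
$L^2$ norms over the curves $x=\mathrm{const}$ stay bounded as
$x\uparrow0$. It is normed as a subspace of $L^2(\d G,\diff s)$, and the
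functions holomorphic near $\overline G$ are dense in it
\cite[Ch.~10]{Du}.

A point $e\in E$ lies on a boundary circle of a component $G'$ of $G$.
Near $\overline{G'}$, let $\lambda_e$ be a M\"obius map which takes the
side of that circle containing $G'$ onto $\D(1;1)$, with
$\lambda_e(e)=0$. Near the other components put $\lambda_e=1$. Let
$\Lambda$ be the product of the functions $\lambda_e^{1/2}$ over the
preimages $e$ of cusps. Then $|\Lambda^2|$ is comparable to $|\varphi'|$
on the collar. We shall use only the following description of the Smirnov
space, which may be taken as its definition:
\[
\calE=\{F\text{ holomorphic on }W;\
\Lambda\cdot(F\circ\varphi)\in H^2(G)\}.
\]
Since $\Gamma_0$ is compact in $W$, the norm $\|F\|_t$ is equivalent to
the $H^2$ norm of $\Lambda\cdot(F\circ\varphi)$. Hence $\calE$ is a
reproducing kernel Hilbert space. It is the orthogonal sum of spaces
attached to the components of $W$, and it contains the constants, so
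$R_t(w,w)>0$. As $t'\to t$, the ratio $w_{t'}/w_t$ tends to $1$ uniformly
on $\Gamma$, so the operator relating the two inner products tends to the
identity in norm. It follows that $R_t(\cdot,w)\in\calE$, and with it
$\beta_t^{\langle w\rangle}$, depends continuously on
$(t,w)\in\R^N\times W$.

Put $L=20\kappa$. Let $\calE_0$ consist of those $F$ for which
$F\circ\varphi$ is holomorphic near $\overline G$ and vanishes to order
at least $L$ at each point of $E$.

\begin{lem}\label{dense}
{\rm(i)} $\calE_0$ is dense in $\calE$.

{\rm(ii)} If $\Lambda^2g\in H^2(G)$ and $\Lambda g\in L^2(\d G)$, then
$\Lambda g\in H^2(G)$.
\end{lem}

\begin{proof}
Put $Z=\prod_{e\in E}\lambda_e$ and
$Z_\eps=\prod_{e\in E}\lambda_e/(\lambda_e+\eps)$. Then $|Z_\eps|\le1$,
and $Z_\eps\to1$ on $\overline G\setminus E$ as $\eps\downarrow0$. For
fixed $\eps$, both $Z_\eps/\Lambda$ and $Z_\eps/Z$ are bounded.

In (ii), the functions $\Lambda gZ_\eps=\Lambda^2g\cdot Z_\eps/\Lambda$
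belong to $H^2(G)$. They converge to $\Lambda g$ in $L^2(\d G)$ and
pointwise in $G$, which proves the claim.

For (i), let $\Lambda g\in H^2(G)$. Then
$\Lambda gZ_\eps^{L+1}\to\Lambda g$ in $H^2(G)$. The function
$gZ_\eps^{L+1}/Z^L$ lies in $H^2(G)$, so it is an $H^2$ limit of
functions $g_k$ holomorphic near $\overline G$. Then
$\Lambda Z^Lg_k\to\Lambda gZ_\eps^{L+1}$, and
$(Z^Lg_k)\circ\varphi^{-1}\in\calE_0$.
\end{proof}

\section{The proof of Theorem \ref{thB}}\label{secB}

\subsection{Preliminaries.}
Since $t(m,n)$ is bounded, it suffices to argue along a sequence for
which $t(m,n)$ converges, say to $t_*$. We write $\Phi$ for
$\Phi_{m,n}$, and $w_*$, $\mu_*$, $R_*$, $\|\cdot\|_*$ for the objects
attached to $t_*$. The set
\[
Y=\varphi(\{\xi\in G;\ \dist(\xi,\d G)\ge x_0\})
\]
is compact in $W$ and contains $S\setminus D$ in its interior.

\begin{lem}\label{laplace}
Let $b_m$ be uniformly bounded measurable functions on $Y$ which converge
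uniformly near $S\setminus D$ to a continuous function $b$. Then
\[
\sqrt m\int_Yb_m\,w_t\,\e^{-mu}\dA\to\int_{\Gamma_0}b\,\diff\mu_*.
\]
\end{lem}

\begin{proof}
On $Y$, outside any neighbourhood of $S\setminus D$, we have
$u\ge c\log(2+|z|^2)$ and $w_t\le(2+|z|^2)^C$, so this part is
negligible. Near $S\setminus D$, the function $u\ge0$ is real-analytic
with $\Delta u=\Delta Q>0$. Along $\Gamma_0$ it equals
$2\Delta Q\,x^2+\calO(x^3)$ in the normal coordinate $x$, and Laplace's
method gives the stated limit. Near an isolated point of $S$, the second
derivative of $u$ in some fixed direction is at least $c$. Integrating
first in that direction, we see that a square of side $\eps$ about the
point contributes $\calO(\eps)$, uniformly in $m$. Now let $\eps\to0$.
\end{proof}

\subsection{From the Smirnov space to polynomials.}

\begin{lem}\label{trial}
For each $F\in\calE_0$ there are $q_m\in H_{m,n}$ such that
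$q_m/\Phi\to F$ locally uniformly on $W$ and
\begin{equation}\label{mass}
\int_\C f|q_m|^2\e^{-mQ}\dA\to\int_\Gamma f|F|^2\diff\mu_*,\qquad
f\in\calC_b(\C).
\end{equation}
\end{lem}

\begin{proof}
Let $g=F\circ\varphi$, so that $|g|\le Cd^L$ on $G_m$ for large $m$. Fix
a smooth $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,2]$ and
$\theta=1$ on $[3,\infty)$, and put
\[
\chi_m=\theta(d/r_m)\,\big(1-\theta(4\dist(\cdot,G)/\delta_m)\big).
\]
For large $m$ this function is smooth, has compact support in $G_m$, and
satisfies $|\dbar\chi_m|\le C/\delta_m$. By Lemma~\ref{loj} we may define
$y_m=(\chi_mg\Psi)\circ\varphi^{-1}$ on $\varphi(G_m)\cap\C$ and $y_m=0$
elsewhere. Then $y_m$ is smooth on $\C$, and it equals $F\Phi$ near any
given compact subset of $W$ when $m$ is large. In particular
$y_m=\calO(|z|^{n-1})$ at infinity.

We first prove \eqref{mass} with $y_m$ in place of $q_m$. By
\eqref{modulus} and Lemma~\ref{laplace}, the integral over $Y$ tends to
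$\int_{\Gamma_0}f|F|^2\diff\mu_*$. Pull the remaining integral back to
the collar and substitute $x=y/\sqrt m$. It becomes
\[
\frac1\pi\iint\big((fw_t)\circ\varphi\big)\,\chi_m^2|g|^2|\varphi'|^2
\e^{-y^2A}\,(1+\calO(x))\,\diff y\,\diff s(\eta),
\]
where the functions are evaluated at $\xi(\eta,y/\sqrt m)$. On the
support of $\chi_m$, Lemma~\ref{loj} and the bound $d\le1$ give
\[
|g|^2\e^{-y^2A}\le\frac{Cd^{2L}}{1+cy^2d^\kappa}\le\frac C{1+y^2}.
\]
Moreover $\chi_m\to1$ for fixed $y$ and $\eta\notin E$. By dominated
convergence and \eqref{gauss}, the limit is
$\int_{\d D}f|F|^2\diff\mu_*$.

Next we estimate $\dbar y_m$. By \eqref{modulus}, the function
$|\Psi|^2\e^{-m\Qh\circ\varphi}$ is at most $C\sqrt m$ on the part of $G$
in the collar. On $G_m\setminus G$ it is at most
$C\sqrt m\,\e^{-m\tilde u}\le C\sqrt m$, because $\varphi$ maps this set
into $D$, where $\Qh=Q$. At a point where $\dbar\chi_m\ne0$ there are two
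possibilities. Either $d\le3r_m$, and then
$|g|^2\le Cr_m^{2L}=Cm^{-4}$; or $x\ge\delta_m/2$, and then
$m\tilde u\ge cm\delta_m^2r_m^\kappa=cm^{1/10}$. Consequently
\[
\int_\C|\dbar y_m|^2\e^{-m\Qh}\dA
=\int_{G_m}|g\Psi\,\dbar\chi_m|^2\e^{-m\Qh\circ\varphi}\dA
\le\frac{C\sqrt m}{\delta_m^2}\big(m^{-4}+\e^{-cm^{1/10}}\big)
\le\frac C{m^2}.
\]

Solve $\dbar v_m=\dbar y_m$ by Lemma~\ref{dbar}, with a fixed $M$ such
that $m\tau-M\le n-1$. Then $q_m=y_m-v_m\in H_{m,n}$ and
$\|v_m\|_{mQ}\to0$, which proves \eqref{mass}. Near a given compact
subset of $W$, the function $F-q_m/\Phi=v_m/\Phi$ is holomorphic. Since
$|\Phi|^2=\sqrt m\,w_t\e^{m\Qh}$, it tends to $0$ in
$L^2_{\rm loc}(W\cap\C)$, and hence locally uniformly on $W\cap\C$. The
maximum principle takes care of a neighbourhood of $\infty$.
\end{proof}

\subsection{From polynomials to the Smirnov space.}

\begin{lem}\label{compact}
If $p_m\in H_{m,n}$ and $\|p_m\|_{mQ}\le1$, then a subsequence of
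$p_m/\Phi$ converges locally uniformly on $W$ to some $F\in\calE$ with
$\|F\|_*\le1$.
\end{lem}

\begin{proof}
The functions $g_m=(p_m\circ\varphi)/\Psi$ and $H_m=\Lambda^2g_m$ are
holomorphic on the union of $G$ and the collar. For
$-m^{-1/2}<x<0$ we have $m\tilde u\le C$. As $\varphi$ is injective on
$G$, \eqref{modulus} gives
\begin{equation}\label{layer}
\int_{-1}^0\int_{\d G}|H_m(\xi(\eta,y/\sqrt m))|^2\,
\diff s(\eta)\,\diff y\le C.
\end{equation}
Cauchy's formula on the curves $x=y/\sqrt m$, averaged over $y$, shows
that the $H_m$ are locally uniformly bounded in $G$. Pass to a
subsequence with $H_m\to H$, and put $g=H/\Lambda^2$ and
$F=g\circ\varphi^{-1}$. Then $p_m/\Phi\to F$ locally uniformly on $W$.

Near each boundary circle, the Laurent coefficients of $H_m$ converge to
those of $H$. By \eqref{layer}, Parseval's identity and Fatou's lemma,
$H\in H^2(G)$. Comparing Fourier coefficients, we also get
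\begin{equation}\label{weak}
H_m(\xi(\eta,y/\sqrt m))\to H(\eta)\quad
\text{weakly in }L^2(\d G\times(-1,0)).
\end{equation}

To obtain the sharp bound for the norm, we count the mass on both sides
of $\d D$. Fix $T>1$ and a finite union $I$ of closed arcs in
$\d G\setminus E$; note that $\varphi$ is injective near $I$. Put
$\gamma_m(\eta,y)=g_m(\xi(\eta,y/\sqrt m))$, and let $X_m$ be the image
under $\varphi$ of $\{\xi(\eta,x);\ \eta\in I,\ |x|<T/\sqrt m\}$. By
\eqref{modulus} and \eqref{Adef},
\begin{multline}\label{strip}
\int_{X_m}|p_m|^2\e^{-mQ}\dA\\
=\frac{1+o(1)}\pi\int_I\int_{-T}^T
|\gamma_m|^2\,w_*(\varphi(\eta))|\varphi'(\eta)|^2\e^{-y^2A(\eta)}
\,\diff y\,\diff s(\eta).
\end{multline}
So $\gamma_m$ is bounded in $L^2(I\times(-T,T))$. If $\vartheta$ is the
angular variable on a boundary circle of radius $r$, the Cauchy--Riemann
equations read
\[
\frac{\d\gamma_m}{\d y}=\pm\frac{\d}{\d\vartheta}
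\bigg(\frac{\gamma_m}{\imag(r\sqrt m\pm y)}\bigg).
\]
The right hand side tends to $0$ in the sense of distributions. Every
weak limit of $\gamma_m$ is therefore independent of $y$, and by
\eqref{weak} it equals $g(\eta)$.

The sets $X_m$ and $Y$ are disjoint for large $m$. We apply weak lower
semicontinuity to \eqref{strip}, and Lemma~\ref{laplace} to the integral
of $|p_m|^2\e^{-mQ}$ over $Y$. Then we let $T\to\infty$ and let $I$
exhaust $\d G\setminus E$. In view of \eqref{gauss}, the result is
\[
\int_{\d G}|g|^2\,\frac{(w_*\circ\varphi)\,|\varphi'|}
{\sqrt{2\pi(\Delta Q)\circ\varphi}}\,\diff s
+\int_{\Gamma_0}|F|^2\diff\mu_*\le1.
\]
In particular $\Lambda g\in L^2(\d G)$. By Lemma~\ref{dense}(ii),
$F\in\calE$, and the inequality says that $\|F\|_*\le1$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thB}.}
The function $R_{m,n}(z,w)=K_{m,n}(z,w)/(\Phi(z)\overline{\Phi(w)})$
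extends to $W\times W$. To prove the uniformity statements we consider
points $\zeta_m\to\zeta$ in $W$, the value $\infty$ being allowed. Put
$\alpha_m=R_{m,n}(\zeta_m,\zeta_m)^{1/2}$, and let $k_m\in H_{m,n}$ be
the unit vector given by $k_m/\Phi=R_{m,n}(\cdot,\zeta_m)/\alpha_m$. Then
\begin{equation}\label{repr}
(p/\Phi)(\zeta_m)=\alpha_m\langle p,k_m\rangle_{mQ},\qquad p\in H_{m,n}.
\end{equation}
By Lemma~\ref{compact}, any subsequence has a further subsequence along
which $k_m/\Phi\to F_\infty$ with $\|F_\infty\|_*\le1$. Along it,
$\alpha_m\to\alpha=F_\infty(\zeta)$.

Let $F\in\calE_0$, and take $q_m$ from Lemma~\ref{trial}. Putting $p=q_m$
in \eqref{repr}, we find $|F(\zeta)|\le\alpha\|F\|_*$. Since $\calE_0$ is
dense, $\alpha\ge R_*(\zeta,\zeta)^{1/2}$. On the other hand,
\[
\alpha=\langle F_\infty,R_*(\cdot,\zeta)\rangle_*
\le R_*(\zeta,\zeta)^{1/2}.
\]
So equality holds in the Cauchy--Schwarz inequality, and
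$F_\infty=R_*(\cdot,\zeta)/\alpha$. Thus
$R_{m,n}(\cdot,\zeta_m)\to R_*(\cdot,\zeta)$ locally uniformly on $W$. As
$R_t$ is continuous in $t$, this proves \eqref{kernel}. If
$\zeta_m=\infty$, the left hand side of \eqref{repr} is a positive
multiple of the coefficient of $z^{n-1}$ in $p$. Then $k_m$ is the
orthonormal polynomial of degree $n-1$, and Cor.~\ref{onp} follows.

For $F$ and $q_m$ as above, \eqref{repr} also gives
$\langle q_m,k_m\rangle_{mQ}\to F(\zeta)/\alpha
=\langle F,F_\infty\rangle_*$, whence
\[
\|k_m-q_m\|_{mQ}\to\|F_\infty-F\|_*.
\]
Together with \eqref{mass}, this shows that
\begin{multline*}
\limsup\bigg|\int_\C f|k_m|^2\e^{-mQ}\dA-
\int_\Gamma f|F_\infty|^2\diff\mu_*\bigg|\\
\le2\|f\|_\infty(1+\|F\|_*)\|F_\infty-F\|_*.
\end{multline*}
The right hand side is as small as we please, by Lemma~\ref{dense}(i).
For finite $\zeta_m$, the two integrals are $\berez_{m,n}f(\zeta_m)$ and
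$\int f\,\diff\beta^{\langle\zeta\rangle}_{t_*}$. By the continuity of
$\beta_t^{\langle w\rangle}$ in $(t,w)$, we obtain \eqref{berlim}.
\hfill$\qed$

\section{Harmonic measure and representing measures}\label{secC}

\subsection{Preliminaries.}
In this section we prove Th.~\ref{thC}. Put $G'=\varphi^{-1}(\Omega)$.
For $z\in\Omega$, the function $R_t(\cdot,z)$ vanishes on the other
components of $W$. A bounded holomorphic function $b$ on $\Omega$ is a
multiplier of the corresponding summand of $\calE$, so
\[
\int b\,\diff\beta_t^{\langle z\rangle}
=\frac{\langle bR_t(\cdot,z),R_t(\cdot,z)\rangle_t}{R_t(z,z)}=b(z).
\]
Thus $\beta_t^{\langle z\rangle}$ is a representing measure whenever
$\Omega$ contains no outpost.

\subsection{The proof of part (i).}
A probability measure on the unit circle which annihilates $\xi^k$ for
all $k\ge1$ is normalized arclength. So if $\Omega$ is simply connected,
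$\omega_z$ is the only representing measure, and the first assertion
follows from Th.~\ref{thB}.

Conversely, suppose that $B^{\langle z\rangle}_{m,n}\to\omega_z$ for all
$z\in\Omega\cap\C$ along some subsequence. If $t$ is a limit point of
$t(m,n)$ along it, then $\beta_t^{\langle z\rangle}=\omega_z$ for these
$z$. The function $R_t(\cdot,z)$ cannot vanish on a curve in $\Omega$, so
$\Omega$ contains no outpost.

Suppose that $G'$ has at least two boundary circles. Let $\gamma$ be the
image of one of them, and write $\omega_z(\gamma)=2\re f(z)$ with $f$
holomorphic in a small disk in $\Omega$. The function
\[
P(z,w)=\int_\gamma R_t(\cdot,w)\overline{R_t(\cdot,z)}\,\diff\mu_t
\]
is holomorphic in $(z,\bar w)$ for $z,w\in\Omega$, and
$P(z,z)=\omega_z(\gamma)R_t(z,z)$. By polarization,
$P(z,w)=(f(z)+\overline{f(w)})R_t(z,w)$ in the disk. Fixing $w$, we see
that $f$ continues to a single-valued meromorphic function on $\Omega$.
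So $\omega_z(\gamma)$ has a single-valued harmonic conjugate. But its
pull-back to $G'$ is $1$ on one circle and $0$ on the others, and by
Hopf's lemma it has non-zero flux through that circle. This is a
contradiction.

\subsection{The proof of part (ii).}
When $m=n/\tau$ we have $\sum t_j=1$. Let $\ell\in\Z^N$ have sum zero.
Multiplication by $\prod(z-a_j)^{\ell_j}$ is unitary from
$(\calE,\|\cdot\|_t)$ onto $(\calE,\|\cdot\|_{t+\ell})$, so
$\beta_{t+\ell}^{\langle z_0\rangle}=\beta_t^{\langle z_0\rangle}$. Hence
$\beta_t^{\langle z_0\rangle}$ is a continuous function of
$(t_2,\dots,t_N)\in(\R/\Z)^{N-1}$. Now $t_j\equiv n\tau_j/\tau$ modulo
$1$, and by Kronecker's theorem every point of this torus is a limit
point. By Th.~\ref{thB}, the limit points of the Berezin measures
therefore form the compact set
\[
\mathcal M=\big\{\beta_t^{\langle z_0\rangle};\
\textstyle\sum t_j=1\big\}.
\]
It remains to show that each representing measure $\nu$ lies in
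$\mathcal M$. Such a parametrization by a torus is known for smoothly
bounded domains \cite{Cl}; we give a direct argument.

As $\mathcal M$ is closed, we may replace $\nu$ by
$(1-\eps)\nu+\eps\omega_{z_0}$. The pull-back of $\nu$ to $\d G'$ then
has an integrable density $\varrho\ge c$. The pull-back of $\mu_t$ has
density $|\Lambda|^2v_t$, where $v_t$ is continuous and positive. Let
$U_t$ be the Poisson extension of $\frac12\log(\varrho/v_t)$ to $G'$. If
$t$ and $t'$ both have sum $1$, then
\[
U_t=U_{t'}+\sum_j(t_j-t_j')\log|\varphi-a_j|,
\]
the last sum being harmonic throughout $G'$. Each boundary circle of $G'$
corresponds to a component $X$ of $\C^*\setminus\Omega$, and the outward
flux of the sum through that circle is $-2\pi\sum_{a_j\in X}(t_j-t_j')$.
Every $X$ contains some $a_j$, and the fluxes of $U_{t'}$ add up to zero.
So we can choose $t$ for which all fluxes of $U_t$ vanish.

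For this $t$ there is a holomorphic function $J$ on $G'$ with
$|J|=\e^{U_t}$. By Jensen's inequality $J\in H^2(G')$, and $1/J$ is
bounded. Put $F_0=(J/\Lambda)\circ\varphi^{-1}$ on $\Omega$, and $F_0=0$
on the rest of $W$. Then $F_0\in\calE$ and
$|F_0|^2\diff\mu_t=\diff\nu$. For $F=bF_0$, with $b$ bounded and
holomorphic on $\Omega$, we get
\[
\langle F,F_0\rangle_t=\int b\,\diff\nu=\frac{F(z_0)}{F_0(z_0)}.
\]
Since $1/J$ is bounded, these $F$ are dense in the summand of $\calE$
attached to $\Omega$. Thus the unit vector $F_0$ is a multiple of
$R_t(\cdot,z_0)$, and $\nu=\beta_t^{\langle z_0\rangle}$. \hfill$\qed$

\subsection{Examples.}
Let $D_1,\dots,D_N$ be any disjoint closed disks, with centres $a_j$ and
radii $r_j$, and let $D$ be their union. Put $u=0$ on $D$ and
\[
u(z)=|z-a_j|^2-r_j^2-r_j^2\log\big(|z-a_j|^2/r_j^2\big)
\]
just outside $D_j$. Extend $u$ so that it is smooth and positive off $D$
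and equals $|z|^2$ far away. The weight
$Q(z)=u(z)+\int_D\log|z-\zeta|^2\dA(\zeta)$ is real-analytic near $D$,
with $\Delta Q=1$ there. For $\tau=\sum r_j^2$, the maximum principle
gives $\Qh=Q-u$. Hence $S=D$ and $\tau_j=r_j^2$. If $N\ge2$, the
conclusion of Th.~\ref{thA}(ii) fails for this weight by
Th.~\ref{thC}(i), and Th.~\ref{thC}(ii) applies for almost every choice
of the radii.

\end{document}
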